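\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}

\title{Inverting moving average filters: the exact order of the constant in the matrix corona theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A moving average driven by $n$ shocks can be inverted by a stable causal filter whenever its transfer function is bounded above and below on the unit disc. This is the matrix corona theorem. How large the inverse may have to be is a long-standing question, and the published bounds do not match in either the number of shocks or the distance from singularity. This paper answers it up to absolute constants. If the singular values of the transfer function lie in $[\delta,1]$, then the worst-case norm of the best inverse is of the exact order
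\[
\delta^{-n-1}\sqrt{(1+\log(1/\delta))(1+n\log(1/\delta))},
\]
uniformly in $n\geq1$ and $0<\delta<1$. For fixed $\delta$, this lowers the known upper bound by a factor of order $\sqrt n$ and shows that no further improvement is possible. The lower bound is realized by moving averages of finite order with $n+1$ components. For infinitely many shocks, the operator lower bounds that guarantee invertibility are characterized by a trace class condition.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many time series models have more observed components than driving shocks. Examples are dynamic factor models, see Anderson and Deistler \cite{ad} and Forni et al.\ \cite{fhlz}, and the linear processes in function spaces of Bosq \cite{bosq} when their innovations have finite rank. Recovering the shocks from present and past observations then means finding an analytic left inverse of a rectangular transfer function. The norm of that inverse measures how strongly observation errors are amplified. Carleson \cite{carleson}, for one shock, and Fuhrmann \cite{fuhrmann}, for finitely many, showed that a bounded inverse exists if the transfer function is bounded below on the unit disc. Vasyunin removed the restriction to finitely many observed components; see Tolokonnikov \cite{tolo} and Nikolski \cite{nikolski}. Treil \cite{treil89} showed that the statement fails for infinitely many shocks.

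The subject here is the quantitative form of these results. Let $C(n,\delta)$ be the worst-case norm of the best inverse, for $n$ shocks and singular values in $[\delta,1]$. For $n=1$, an upper bound of order $\delta^{-2}\log(1/\delta)$ as $\delta\to0$ goes back to Uchiyama; see Nikolski \cite{nikolski} and Trent \cite{trent}. Treil \cite{treil02} gave a lower bound of order $\delta^{-2}\log\log(1/\delta)$. For general $n$, Trent and Zhang \cite{tz} and Treil and Wick \cite{tw05} obtained bounds of the form
\begin{equation}\label{eq:old}
C(n,\delta)\leq\delta^{-1}+c\,n\,\delta^{-n-1}\log(1/\delta)
\end{equation}
with an absolute constant $c$. Treil \cite{treil04} proved that $C(n,\delta)$ does grow exponentially in $n$ when $\delta$ is small. To the author's knowledge these are the best published estimates. They leave the order of $C(n,\delta)$ undetermined in each of the two variables.

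The main contribution of this paper is the two-sided estimate
\[
C(n,\delta)\asymp\delta^{-n-1}\sqrt{(1+\log(1/\delta))(1+n\log(1/\delta))},
\]
with absolute constants, for all $n$ and $\delta$. The power of $\delta$ and the logarithm in \eqref{eq:old} are therefore both necessary, while the factor $n$ has to be replaced by $\sqrt n$.

The upper bound starts from Wolff's $\db$-method, in the Hilbert space form of Trent \cite{trent} and Treil and Wick \cite{tw05}. The new step localizes the estimates to the region where the determinant of the Gram matrix is nearly minimal. There, a truncated convex function of the singular values takes the place of the log-determinant. The lower bound is a Bellman function argument in the tradition of Burkholder \cite{burkholder}, and it relies on the disc theorem of Poletsky \cite{poletsky} and Bu and Schachermayer \cite{bs}. Symmetries reduce it to an ordinary differential inequality.

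Section \ref{sec:setting} fixes the notation and formulates the problem. Section \ref{sec:results} states the bounds and their consequence for infinitely many shocks. Some remaining questions are listed in Section \ref{sec:conclusion}, and all proofs are collected in Section \ref{sec:proof}.

\section{Setting}
\label{sec:setting}

Let $\D$ be the open unit disc, $\T$ its boundary and $m$ the normalized Lebesgue measure on $\T$. Vector norms are denoted by $|\cdot|$, the Hilbert--Schmidt norm by $\|\cdot\|_{\rm HS}$, and the norm in $L^2(m)$ and the Hardy space $H^2$ by $\|\cdot\|_2$. Inequalities between self-adjoint operators are meant in the sense of quadratic forms.

Let $E$ and $H$ be separable complex Hilbert spaces. A {\em filter} from $E$ to $H$ is an analytic function $\Psi(z)=\sum_{k\geq0}\psi_kz^k$ on $\D$, with values in the bounded operators from $E$ to $H$, such that $\|\Psi\|_\infty=\sup_{z\in\D}\|\Psi(z)\|<\infty$. If $(\varepsilon_j\colon j\in\mathbb{Z})$ is a standard white noise in $E=\C^n$, then $\Psi$ defines the $H$-valued moving average
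\[
X_j=\sum_{k=0}^\infty\psi_k\varepsilon_{j-k},\qquad j\in\mathbb{Z}.
\]
Polynomial filters correspond to moving averages of finite order.

An {\em inverse} of $\Psi$ is a filter $G$ from $H$ to $E$ with $G(z)\Psi(z)=I$ on $\D$. Applied to $(X_j)$, it returns the shocks. If the observations carry a stationary error with a spectral density and unit variance, then the supremum of the resulting mean squared errors is $\|G\|_\infty^2$. Inverses are usually not unique, so the relevant quantity is
\[
c(\Psi)=\inf\{\|G\|_\infty\colon G\Psi=I\},
\]
where $\inf\emptyset=\infty$. By Montel's theorem, a bounded sequence of filters has a subsequence that converges pointwise on $\D$, in the weak operator topology, to a filter. In particular, a finite infimum is attained.

A filter can have an inverse only if it is uniformly bounded below. After scaling, this is the {\em corona condition}
\begin{equation}\label{eq:corona}
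\delta^2I\leq\Psi(z)^*\Psi(z)\leq I,\qquad z\in\D,
\end{equation}
for some $0<\delta<1$. The constant in the matrix corona theorem is
\[
C(n,\delta)=\sup\{c(\Psi)\colon \Psi\text{ is a filter from }\C^n\text{ to }\ell^2\text{ satisfying \eqref{eq:corona}}\}.
\]
Throughout, write $L=\log(1/\delta)$.

\section{The size of inverse filters}
\label{sec:results}

\subsection{Finitely many shocks}

The first result improves on \eqref{eq:old}.

\begin{theorem}\label{th:upper}
For all $n\geq1$ and $0<\delta<1$,
\[
C(n,\delta)\leq106\,\delta^{-n-1}\sqrt{(1+L)(1+nL)}.
\]
\end{theorem}

The proof bounds a bilinear form by the product of two square functions. In the derivation of \eqref{eq:old}, each of them costs a factor $\sqrt{nL}$. One of the two can absorb the weight $\det(\Psi^*\Psi/\delta^2)^{1/2}$ at no extra cost. With the reciprocal weight, the other has a bound that does not involve $n$.

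The lower bounds are stated with a separate threshold for each shock, as this is needed in Section \ref{sec:infinite}.

\begin{theorem}\label{th:lower}
Let $D=\diag(\delta_1,\ldots,\delta_n)$ with $0<\delta_i<1$. Suppose that $c(\Psi)\leq C<\infty$ for every polynomial filter $\Psi$ from $\C^n$ to $\C^{n+1}$ with $D^2\leq\Psi^*\Psi\leq I$ on $\D$.
\begin{enumerate}
\item[(i)] It holds that $C^2\geq2(\det D)^{-2}\sum_{i=1}^n\delta_i^{-2}\log(1/\delta_i)$.
\item[(ii)] If $D=\delta I$, then also $C\geq\sqrt{2n+2}\;\delta^{-n-1}\big(L-\frac1{2n+2}\big)$.
\end{enumerate}
\end{theorem}

Part {\em (i)} is the stronger bound for $\delta$ near one, and part {\em (ii)} for $\delta$ near zero. Together they match Theorem \ref{th:upper}, which gives the main result.

\begin{theorem}\label{th:main}
For all $n\geq1$ and $0<\delta<1$,
\[
\frac25\leq\frac{C(n,\delta)}{\delta^{-n-1}\sqrt{(1+L)(1+nL)}}\leq106.
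\]
The lower bound remains true if the supremum defining $C(n,\delta)$ is restricted to polynomial filters from $\C^n$ to $\C^{n+1}$.
\end{theorem}

Three special cases can be read off directly.

\begin{cor}
\begin{enumerate}
\item[(i)] For each fixed $\delta\in(0,1)$, $C(n,\delta)$ is of exact order $\sqrt n\,\delta^{-n}$ as $n\to\infty$.
\item[(ii)] Uniformly in $n\geq1$ and $\delta\leq1/2$, $C(n,\delta)$ is of exact order $\sqrt n\,\delta^{-n-1}\log(1/\delta)$.
\item[(iii)] A sequence $C(n,\delta_n)$ is bounded if and only if $n\log(1/\delta_n)$ is bounded.
\end{enumerate}
\end{cor}

\subsection{Infinitely many shocks}
\label{sec:infinite}

By part {\em (i)} of the corollary and a direct sum construction, no $\delta<1$ in \eqref{eq:corona} guarantees invertibility when $\dim E=\infty$. It is then natural to replace $\delta I$ by an operator. The next theorem identifies all operators that suffice.

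\begin{theorem}\label{th:infinite}
Let $D$ be an invertible operator on $E=\ell^2$ with $0\leq D\leq I$. The following statements are equivalent.
\begin{enumerate}
\item[(i)] Every filter $\Psi$ from $E$ to $\ell^2$ with $D^2\leq\Psi^*\Psi\leq I$ on $\D$ has an inverse.
\item[(ii)] The operator $I-D$ is of trace class.
\end{enumerate}
\end{theorem}

Sufficiency of trace class conditions is essentially known from Treil and Wick \cite{tw05,tw09}, and a short proof is included for completeness. The point of Theorem \ref{th:infinite} is that no weaker lower bound will do.

\section{Conclusions}
\label{sec:conclusion}

The constant in the matrix corona theorem has been determined up to absolute factors, jointly in the number of shocks and the corona parameter. The worst case occurs already for moving averages of finite order with a single redundant component.

Two questions are left open. No attempt was made to optimize the numerical constants in Theorem \ref{th:main}, and it is not shown that $C(n,\delta)\delta^n/\sqrt n$ converges as $n\to\infty$. In addition, the disc theorem gives no control of the order of the nearly extremal moving averages. It would be useful to know the corresponding constant when this order is bounded.

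\section{Proofs}
\label{sec:proof}

It is convenient to transpose and to look for right inverses of $n\times d$ matrix functions $F$. Two published results are used.

\medskip\noindent
{\bf Toeplitz corona theorem} (Arveson \cite{arveson}, Sz.-Nagy and Foias \cite{nf}, Schubert \cite{schubert}). {\em Let $F$ be a bounded analytic $n\times d$ matrix function on $\D$. Suppose that for every $h\in H^2(\C^n)$ there is $u\in H^2(\C^d)$ with $Fu=h$ and $\|u\|_2\leq K\|h\|_2$. Then there is an analytic $G$ with $FG=I$ and $\|G\|_\infty\leq K$.}

\medskip\noindent
{\bf Disc theorem} (Poletsky \cite{poletsky}, Bu and Schachermayer \cite{bs}). {\em Let $\Omega\subset\C^N$ be open and $\Phi\colon\Omega\to\mathbb{R}$ continuous. Call $f$ a disc in $\Omega$ if it is analytic near $\overline\D$ and $f(\overline\D)\subset\Omega$. Then
\[
\hat\Phi(p)=\inf\Big\{\int_\T\Phi\circ f\,dm\colon f\text{ is a disc in }\Omega,\ f(0)=p\Big\}
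\]
is plurisubharmonic on $\Omega$, the value $-\infty$ being permitted.}

\medskip
Write $\Delta=\partial\db$, $|\nabla f|^2=|\partial f|^2+|\db f|^2$ and $d\mu=\frac2\pi\log\frac1{|z|}\,dA$, where $dA$ is area measure on $\D$. For $f$ smooth near $\overline\D$, Green's formula reads
\begin{equation}\label{eq:green}
\int_\T f\,dm-f(0)=\int_\D\Delta f\,d\mu.
\end{equation}
In particular, $\int_\D|\omega'|^2d\mu\leq\|\omega\|_2^2$ for analytic $\omega$. The next lemma is due to Uchiyama; see \cite{nikolski,tw05}.

\begin{lemma}\label{lem:uch}
Let $\varphi$ be continuous and subharmonic near $\overline\D$, with oscillation at most $R$ on $\overline\D$, and smooth on an open set $U\subset\D$. Then every vector-valued $\omega$ analytic near $\overline\D$ satisfies
\[
\int_U|\omega|^2\Delta\varphi\,d\mu\leq eR\|\omega\|_2^2.
\]
\end{lemma}

\begin{proof}[\bf Proof]
If $\varphi$ is smooth, it may be normalized so that $0\leq\varphi\leq1$ on $\overline\D$. Then
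\[
\Delta(e^\varphi|\omega|^2)=e^\varphi\big(|\omega|^2\Delta\varphi+|\omega'+\omega\,\partial\varphi|^2\big)\geq|\omega|^2\Delta\varphi,
\]
and \eqref{eq:green} applies. In general, mollify $\varphi$. The mollified functions converge uniformly on $\overline\D$, and their Laplacians are nonnegative and converge to $\Delta\varphi$ on $U$. Fatou's lemma gives the claim.
\end{proof}

In Lemmas \ref{lem:dual}--\ref{lem:b}, $F$ is an $n\times d$ matrix function that is analytic near $\overline\D$, where $W=FF^*$ satisfies
\begin{equation}\label{eq:standing}
I\leq W\leq\delta^{-2}I\qquad\text{and}\qquad\det(\delta^2W)\geq e^{-M}.
\end{equation}
Put $x=M+\log\det(\delta^2W)$, so that $0\leq x\leq M$. The choice $M=2nL$ is always possible, and then $x=\log\det W$.

Let $F^+=F^*W^{-1}$, and let $P=I-F^+F$ be the orthogonal projection onto $\ker F$. Since $\partial W=F'F^*$ and $\db W=FF'^*$, differentiation gives
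\begin{equation}\label{eq:deriv}
\begin{aligned}
\partial F^+&=-F^+F'F^+,&\qquad \db F^+&=PF'^*W^{-1},\\
\partial P&=-F^+F'P,&\db P&=-PF'^*W^{-1}F.
\end{aligned}
\end{equation}
As $\partial x=\tr(F'F^+)$, it follows that
\begin{equation}\label{eq:curv}
\Delta x=\tr(W^{-1}F'PF'^*)=\|W^{-1/2}F'P\|_{\rm HS}^2.
\end{equation}
For a polynomial row $\eta$ of length $d$ and a polynomial column $h$ of length $n$, set
\[
\xi=\eta P\qquad\text{and}\qquad u_0=F^+h.
\]
By \eqref{eq:deriv},
\begin{equation}\label{eq:xiu}
\begin{aligned}
\partial\xi&=(\partial\xi)P,&\qquad\db\xi&=-\xi F'^*W^{-1}F,\\
\partial u_0&=F^+(h'-F'u_0),&\db u_0&=PF'^*W^{-1}h.
\end{aligned}
\end{equation}
The following lemma is a weighted form of the duality argument in \cite{trent,tw05}.

\begin{lemma}\label{lem:dual}
Suppose that, for all polynomial $\eta$ and $h$,
\begin{equation}\label{eq:ab}
\int_\D e^{x/2}|\nabla\xi|^2d\mu\leq a\|\xi\|_2^2
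\qquad\text{and}\qquad
\int_\D e^{-x/2}|\nabla u_0|^2d\mu\leq b\|h\|_2^2.
\end{equation}
Then $F$ has an analytic right inverse of norm at most $\sqrt{1+ab}$.
\end{lemma}

\begin{proof}[\bf Proof]
By \eqref{eq:xiu}, $\db(\eta u_0)=\xi F'^*W^{-1}h$. Applying $\partial$ and using \eqref{eq:xiu} again yields
\[
\Delta(\eta u_0)=(\partial\xi)F'^*W^{-1}h+\xi F'^*W^{-1}(h'-F'u_0)=\partial\xi\,\db u_0-\db\xi\,\partial u_0.
\]
If $\eta(0)=0$, then \eqref{eq:green}, the Cauchy--Schwarz inequality and \eqref{eq:ab} imply
\[
\Big|\int_\T\eta u_0\,dm\Big|\leq\int_\D|\nabla\xi||\nabla u_0|\,d\mu\leq\sqrt{ab}\,\|\eta P\|_2\|h\|_2.
\]
By the Riesz representation theorem there is $v\in L^2(\C^d)$ with $v=Pv$ and $\|v\|_2\leq\sqrt{ab}\,\|h\|_2$ such that $\int_\T\eta(u_0-v)\,dm=0$ for all such $\eta$. Hence $u=u_0-v$ belongs to $H^2(\C^d)$ and solves $Fu=h$. Since $u_0$ and $v$ are pointwise orthogonal and $|u_0|\leq|h|$, it holds that $\|u\|_2^2\leq(1+ab)\|h\|_2^2$. Weak limits extend this to all $h\in H^2(\C^n)$, and the Toeplitz corona theorem applies.
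\end{proof}

\begin{lemma}\label{lem:a}
The first inequality in \eqref{eq:ab} holds with $a=(2+9eM)e^M$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $f_1,\ldots,f_n$ be the rows of $F$. The exterior products
\[
V=e^{M/2}\delta^nf_1\wedge\cdots\wedge f_n\qquad\text{and}\qquad\omega=\eta\wedge V=\xi\wedge V
\]
are analytic. They satisfy $|V|^2=e^x$, and hence $|V'|^2=\Delta e^x=e^x(|\partial x|^2+\Delta x)$. Both $\xi$ and $\partial\xi$ are orthogonal to the rows of $F$. Therefore $|\omega|^2=e^x|\xi|^2$ and
\[
e^x|\partial\xi|^2=|\partial\xi\wedge V|^2=|\omega'-\xi\wedge V'|^2\leq2|\omega'|^2+2|\omega|^2(|\partial x|^2+\Delta x).
\]
Moreover, $|\db\xi|^2\leq|\xi|^2\Delta x$ by \eqref{eq:curv} and \eqref{eq:xiu}. The function $\varphi=3x+4e^{-x/2}$ has oscillation at most $3M$, and
\[
\Delta\varphi=(3-2e^{-x/2})\Delta x+e^{-x/2}|\partial x|^2\geq e^{-x/2}(|\partial x|^2+\Delta x).
\]
Combining these bounds gives $e^{x/2}|\nabla\xi|^2\leq2|\omega'|^2+3|\omega|^2\Delta\varphi$. The assertion follows from Lemma \ref{lem:uch} and $\|\omega\|_2^2\leq e^M\|\xi\|_2^2$.
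\end{proof}

Part {\em (ii)} of the next lemma is the dimension-free estimate behind Theorem \ref{th:upper}.

\begin{lemma}\label{lem:b}
\begin{enumerate}
\item[(i)] The second inequality in \eqref{eq:ab} holds with $b=2+8eM$.
\item[(ii)] If $M=2nL$, then it holds with $b=229(1+L)$.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
Put $S=\|W^{-1/2}F'F^+\|_{\rm HS}^2$. Since $|F^+v|=|W^{-1/2}v|\leq|v|$, \eqref{eq:xiu} gives
\begin{equation}\label{eq:gradu}
|\nabla u_0|^2\leq2|h'|^2+2S|h|^2+|PF'^*W^{-1}h|^2.
\end{equation}
Apply formula \eqref{eq:curv} to the matrix function $(F,I)$. The upper left block of its kernel projection is
\[
I-F^*(I+W)^{-1}F=P+F^+W(I+W)^{-1}(F^+)^*.
\]
Because $W\geq I$, it holds that $W(I+W)^{-1}\geq\frac12I$ and $(I+W)^{-1}\geq\frac12W^{-1}$. Consequently,
\begin{equation}\label{eq:logdet}
\Delta\log\det(I+W)\geq\tr\big((I+W)^{-1}F'PF'^*\big)+\tfrac14S.
\end{equation}

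{\em (i)} The right-hand side of \eqref{eq:logdet} is at least $\frac12\Delta x+\frac14S$, and the last term in \eqref{eq:gradu} is at most $|h|^2\Delta x$. Thus
\[
|\nabla u_0|^2\leq2|h'|^2+8|h|^2\Delta\log\det(I+W).
\]
For $0<\lambda\leq\delta^{-2}$, the ratio $(1+\delta^{-2})/(1+\lambda)$ lies between $1$ and $\delta^{-2}/\lambda$. Hence $\log\det(I+W)$ has oscillation at most $M$, and Lemma \ref{lem:uch} gives the claim.

{\em (ii)} The first step bounds \eqref{eq:gradu} by Laplacians of functions that vanish to second order at $W=I$. Let $t_1\geq\cdots\geq t_n\geq0$ be the logarithms of the eigenvalues of $W$, so that $x=\sum_it_i$. With $\gamma(t)=2\log\cosh(t/2)$, define
\[
N=\sum_{i=1}^n\gamma(t_i)=2\log\det\frac{I+W}2-\log\det W.
\]
For $\lambda\geq1$, it holds that $2/(1+\lambda)-1/\lambda\geq(\lambda-1)/(2\lambda^2)$. Therefore \eqref{eq:curv} and \eqref{eq:logdet} imply
\begin{equation}\label{eq:N}
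2\Delta N\geq S+\tr\big(W^{-1}(W-I)W^{-1}F'PF'^*\big).
\end{equation}
Only $W\geq I$ was used to derive this inequality.

Replacing $h(z)$ by $h(rz)$ and letting $r\uparrow1$, it may be assumed that $h$ has no zeros on $\T$. By the Fej\'er--Riesz theorem there is a scalar polynomial $q$ without zeros in $\overline\D$ such that $|q|=|h|$ on $\T$. Then $g=h/q$ is analytic near $\overline\D$, and $|g|\leq1$ on $\overline\D$.

Append $g$ to $F$ as an additional column, and mark the quantities belonging to $\tilde F=(F,g)$ with a tilde. Then $\tilde W=W+gg^*$, so that $\tilde W-I\geq gg^*$. Since $\ker F\oplus\{0\}\subset\ker\tilde F$, also $\tilde F'\tilde P\tilde F'^*\geq F'PF'^*$. Finally, $\tilde W^{-1}g=W^{-1}g/(1+g^*W^{-1}g)$, where the denominator is at most $2$ on $\overline\D$. Inequality \eqref{eq:N} for $\tilde F$ now gives
\[
2\Delta\tilde N\geq|PF'^*\tilde W^{-1}g|^2\geq\tfrac14|PF'^*W^{-1}g|^2.
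\]
Together with $S\leq2\Delta N$, this turns \eqref{eq:gradu} into
\begin{equation}\label{eq:gradu2}
|\nabla u_0|^2\leq2|h'|^2+|q|^2(4\Delta N+8\Delta\tilde N).
\end{equation}

The second step truncates $N$. The convex conjugate of $\gamma$ is
\[
\gamma^*(v)=(1+v)\log(1+v)+(1-v)\log(1-v),
\]
which is continuous and nonnegative on $[0,1]$ and vanishes at $0$. For an integer $k\geq1$, set
\[
N_k=\max\Big\{\sum_{i=1}^n\big(v_it_i-\gamma^*(v_i)\big)\colon1\geq v_1\geq\cdots\geq v_n\geq0,\ \sum_{i=1}^nv_i\leq k\Big\}.
\]
Each partial sum $t_1+\cdots+t_j$ is subharmonic, being twice the logarithm of the operator norm of the analytic function $\bigwedge^jF$. For decreasing $v$, the sum $\sum_iv_it_i$ is a nonnegative combination of these partial sums. Hence $N_k$ is a continuous supremum of subharmonic functions and therefore subharmonic. Moreover, $0\leq N_k\leq kt_1$.

Without the constraint on $\sum_iv_i$, the maximum equals $N$ and is attained at $v_i=\tanh(t_i/2)\leq t_i/2$. Thus $N_k=N$ wherever $x<2k$. The same statements hold for $\tilde N_k$. On $\overline\D$, it holds that $\log\det\tilde W\leq x+\log2$ and $t_1\leq\tilde t_1\leq2L+1$. Therefore $N_k=N$ and $\tilde N_k=\tilde N$ on
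\[
U_k=\{z\in\D\colon x(z)<2k-1\},
\]
and Lemma \ref{lem:uch} gives
\begin{equation}\label{eq:local}
\int_{U_k}|q|^2(4\Delta N+8\Delta\tilde N)\,d\mu\leq12ek(2L+1)\|h\|_2^2.
\end{equation}

It remains to sum over $k$. With $a_k=\min\{1,e^{3/2-k}\}$, it holds that $e^{-x/2}\leq\sum_ka_k1_{U_k}$ on $\D$ and $\sum_kka_k<3.5$. By \eqref{eq:gradu2} and \eqref{eq:local},
\[
\int_\D e^{-x/2}|\nabla u_0|^2d\mu\leq\big(2+42e(2L+1)\big)\|h\|_2^2\leq229(1+L)\|h\|_2^2.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:upper}]
Assume first that $\Psi$ has finitely many rows and satisfies the inequalities in \eqref{eq:corona} on a neighborhood of $\overline\D$ where it is analytic. Then $F=\delta^{-1}\Psi^\top$ satisfies \eqref{eq:standing} with $M=2nL$. By Lemmas \ref{lem:a} and \ref{lem:b}, \eqref{eq:ab} holds with
\[
a=49(1+nL)\delta^{-2n}\qquad\text{and}\qquad b=229(1+L).
\]
Lemma \ref{lem:dual} gives $c(\Psi)\leq\delta^{-1}\sqrt{1+ab}$. This proves the assertion, because $1+49\cdot229<106^2$.

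For general $\Psi$, fix $r<1$ and $\delta'<\delta$, and keep only the first $d$ rows of $\Psi(rz)$. These truncations converge to $\Psi(rz)$ uniformly near $\overline\D$. For large $d$, the case already treated applies with $\delta'$ in place of $\delta$. The resulting inverse, extended by zero columns, is an inverse of $\Psi(rz)$. Let $\delta'\uparrow\delta$ and $r\uparrow1$, and use Montel's theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:lower}]
The proof first constructs a plurisubharmonic function from the constant $C$. Let $\mathcal K$ be the open set of $n\times(n+1)$ matrices $A$ for which $AA^*-D^2$ and $I-AA^*$ are positive definite. Let $\Omega$ be the set of triples $(A,\eta,h)$, where $A\in\mathcal K$, $\eta$ is a row of length $n+1$ and $h\in\C^n$. With $A^+=A^*(AA^*)^{-1}$ and $P_A=I-A^+A$, define
\[
\Phi(A,\eta,h)=\frac C2\big(|\eta P_A|^2+|h|^2\big)-\re(\eta A^+h).
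\]

Let $(F,\eta,h)$ be a disc in $\Omega$. The Taylor polynomials of $F$ of large degree map $\overline\D$ into $\mathcal K$. By assumption, transposition and Montel's theorem, $F$ has an analytic right inverse $G$ with $\|G\|_\infty\leq C$. Since $G=F^++P_FG$, almost everywhere on $\T$,
\[
\Phi(F,\eta,h)=\frac C2\big(|\eta P_F|^2+|h|^2\big)+\re(\eta P_FGh)-\re(\eta Gh)\geq-\re(\eta Gh).
\]
The function $\eta Gh$ is bounded and analytic. Hence the mean of $\Phi$ over the boundary of the disc is at least $-C|\eta(0)||h(0)|$. The disc theorem shows that $\hat\Phi$ is a finite plurisubharmonic function with
\begin{equation}\label{eq:env}
-C|\eta||h|\leq\hat\Phi(A,\eta,h)\leq\Phi(A,\eta,h).
\end{equation}

Next, symmetry is used to remove variables. For a unitary matrix $U$ and a row $\beta$ of length $n$, the map $(A,\eta,h)\mapsto(AU,(\eta+\beta A)U,h)$ is a linear automorphism of $\Omega$. It changes $\Phi$ by the pluriharmonic term $-\re(\beta h)$, and therefore changes $\hat\Phi$ in the same way.

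Put $L_i=\log(1/\delta_i)$. For $y$ in the box $Y=\prod_i(-L_i,0)$, write $s(y)=\sum_iy_i$ and
\[
A_y=\big(\diag(e^{y_1},\ldots,e^{y_n}),0\big),\qquad\eta_y=(0,\ldots,0,e^{-s(y)}),\qquad w(y,h)=\hat\Phi(A_y,\eta_y,h).
\]
Suppose that $A$ has orthogonal rows of lengths $e^{y_1},\ldots,e^{y_n}$ and that $|\det\binom A\eta|=1$. Then $|\eta P_A|=e^{-s(y)}$, so $A=A_yU$ and $\eta P_A=\eta_yU$ for some unitary $U$. As $\eta=\eta P_A+(\eta A^+)A$, the symmetry gives
\begin{equation}\label{eq:sym}
\hat\Phi(A,\eta,h)=w(y,h)-\re(\eta A^+h).
\end{equation}

Three analytic maps into $\Omega$ now provide the required properties of $w$. First, apply the sub-mean value inequality to the disc $z\mapsto(A_y,z\eta_y,h)$. Together with \eqref{eq:env} and \eqref{eq:sym}, it shows that
\begin{equation}\label{eq:wbounds}
0\leq w(y,h)\leq\frac C2\big(e^{-2s(y)}+|h|^2\big).
\end{equation}
Second, let $y$ be replaced by a complex vector $\zeta$ with $\re\zeta\in Y$. By \eqref{eq:sym}, the plurisubharmonic function $\zeta\mapsto\hat\Phi(A_\zeta,\eta_\zeta,h)$ equals $w(\re\zeta,h)$. Hence $w(\cdot,h)$ is convex on $Y$.

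Third, fix an index $i$ and real numbers $\epsilon,\tau,\theta$. Let $e_i$ be the $i$th unit vector and $E_{i,n+1}$ the matrix unit, and consider
\[
A(z)=e^{\tau z}\big(A_y+\epsilon ze^{y_i}E_{i,n+1}\big),\qquad\eta(z)=e^{-n\tau z}\eta_y,\qquad h(z)=h+\theta ze_i.
\]
This is a disc in $\Omega$ if $\epsilon$ and $\tau$ are small, locally uniformly in $y$. The rows of $A(z)$ are orthogonal, and $\det\binom{A(z)}{\eta(z)}=1$. For $z\in\T$, the logarithms of the row lengths form the vector $y+\tau\re(z)\one+\kappa e_i$, where $\one=(1,\ldots,1)^\top$ and $\kappa=\frac12\log(1+\epsilon^2)$. Only the $i$th entry of $\eta(z)A(z)^+$ can be nonzero, and on $\T$ it equals
\[
\frac{\epsilon}{1+\epsilon^2}\,e^{-y_i-s(y)}\,\bar z\,e^{-(n+1)\tau z}.
\]
Since $\int_\T\bar ze^{-(n+1)\tau z}(h_i+\theta z)\,dm=\theta-(n+1)\tau h_i$, the sub-mean value inequality and \eqref{eq:sym} yield
\begin{multline}\label{eq:key}
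w(y,h)+\frac{\epsilon}{1+\epsilon^2}\,e^{-y_i-s(y)}\big(\theta-(n+1)\tau\re h_i\big)\\
\leq\int_\T w\big(y+\tau\re(z)\one+\kappa e_i,\,h+\theta ze_i\big)\,dm(z).
\end{multline}

Below, a subscript $\rho$ denotes convolution in $y$ with a smooth even probability density supported in the ball of radius $\rho$. It preserves convexity and, by Jensen's inequality, does not decrease $e^{-y_i-s(y)}$. Finite convex functions on $Y$ are continuous, so their convolutions converge pointwise as $\rho\to0$.

{\em (i)} The function $v(y)=\sup_h\{w(y,h)-\frac C2|h|^2\}$ is convex, and $0\leq v(y)\leq\frac C2e^{-2s(y)}$ by \eqref{eq:wbounds}. Take $\tau=0$ and $\theta=r\epsilon$ with $r\geq0$ in \eqref{eq:key}. As $\int_\T|h+\theta ze_i|^2dm=|h|^2+\theta^2$, it follows that
\[
v(y)+\frac{r\epsilon^2}{1+\epsilon^2}\,e^{-y_i-s(y)}\leq v(y+\kappa e_i)+\frac C2r^2\epsilon^2.
\]
The same inequality holds for $v_\rho$. Divide by $\epsilon^2$ and let $\epsilon\to0$ to obtain
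\[
re^{-y_i-s(y)}\leq\tfrac12\partial_{y_i}v_\rho(y)+\tfrac C2r^2,\qquad r\geq0.
\]
Optimizing over $r$ gives $\partial_{y_i}v_\rho(y)\geq C^{-1}e^{-2y_i-2s(y)}$. Now let $y(t)=-(1-t)(L_1,\ldots,L_n)$ and $0<t_0<t_1<1$. For small $\rho$, convexity implies
\[
v_\rho(y(t_1))-v_\rho(y(t_0))\geq\frac{t_1-t_0}C\sum_{i=1}^nL_ie^{-2y_i(t_0)-2s(y(t_0))}.
\]
Let $\rho\to0$, and then $t_0\to0$ and $t_1\to1$. The bounds on $v$ give $C/2\geq C^{-1}(\det D)^{-2}\sum_iL_i\delta_i^{-2}$, as claimed.

{\em (ii)} Take $h=n^{-1/2}\one$, $\theta=0$ and $\tau=-r\epsilon$ with $r\geq0$ in \eqref{eq:key}, and drop $h$ from the notation. Convolution and a Taylor expansion as $\epsilon\to0$ give
\[
(n+1)n^{-1/2}re^{-y_i-s(y)}\leq\tfrac12\partial_{y_i}w_\rho(y)+\tfrac14r^2\partial_{\one}^2w_\rho(y),
\]
where $\partial_\one=\sum_j\partial_{y_j}$. Sum over $i$ and restrict to the diagonal. The function $p(t)=w_\rho(t\one)$ then satisfies
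\[
(n+1)\sqrt n\,re^{-(n+1)t}\leq\tfrac12p'(t)+\tfrac n4r^2p''(t),\qquad r\geq0.
\]
This forces $p'>0$, $p''>0$ and $p'p''\geq2(n+1)^2e^{-2(n+1)t}$. Let $-L<t_0\leq t\leq t_1<0$ and let $\rho$ be small. Integration gives
\[
p'(t)^2\geq(2n+2)e^{-2(n+1)t_0}\big(1-e^{-2(n+1)(t-t_0)}\big).
\]
Using $\sqrt u\geq u$ on $[0,1]$ and integrating once more leads to
\[
p(t_1)-p(t_0)\geq\sqrt{2n+2}\;e^{-(n+1)t_0}\Big(t_1-t_0-\frac1{2n+2}\Big).
\]
Let $\rho\to0$, and then $t_0\to-L$ and $t_1\to0$. By \eqref{eq:wbounds}, the upper limit of the left-hand side is at most $C$. This is the assertion.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:main}]
The upper bound is Theorem \ref{th:upper}. Let $C$ be the supremum of $c(\Psi)$ over the polynomial filters from $\C^n$ to $\C^{n+1}$ that satisfy \eqref{eq:corona}. Put $Q=(1+L)(1+nL)$. There are three cases.

If $nL\leq1/2$, then $Q\leq9/4$. A constant filter shows that $C\geq\delta^{-1}$, so that $C\delta^{n+1}\geq e^{-1/2}\geq\frac25\sqrt Q$.

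If $nL\geq1/2$ and $L\leq1$, then $Q\leq6nL$. Part {\em (i)} of Theorem \ref{th:lower} gives $C\delta^{n+1}\geq\sqrt{2nL}\geq\sqrt{Q/3}$.

If $L\geq1$, then $Q\leq(2n+2)L^2$. Part {\em (ii)} of Theorem \ref{th:lower} gives $C\delta^{n+1}\geq\frac34L\sqrt{2n+2}\geq\frac34\sqrt Q$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:infinite}]
Assume {\em (ii)}. Put $\delta=\frac12\|D^{-1}\|^{-1}$ and $M=1-2\log\det D<\infty$. Let $\Psi_n$ be the restriction of $\Psi$ to the span of the first $n$ vectors of an orthonormal eigenbasis of $D$. Then $\Psi_n^*\Psi_n\geq4\delta^2I$ and $\det(\Psi_n^*\Psi_n)\geq e^{1-M}$. After the dilation and truncation in the proof of Theorem \ref{th:upper}, condition \eqref{eq:standing} therefore holds for $\delta^{-1}\Psi_n^\top$. Lemmas \ref{lem:dual} and \ref{lem:a} and part {\em (i)} of Lemma \ref{lem:b} give
\[
c(\Psi_n)\leq\delta^{-1}\big(1+(2+9eM)e^{M/2}\big).
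\]
This bound does not depend on $n$. A subsequential limit of the corresponding inverses is an inverse of $\Psi$.

Assume now that {\em (ii)} fails. Then there are an orthonormal sequence $(e_i)$ and numbers $\delta_i\in(0,1)$ with $\sum_i\log(1/\delta_i)=\infty$ and
\[
D^2\leq I-\sum_i(1-\delta_i^2)e_ie_i^*.
\]
Indeed, if $I-D$ is compact, take the eigenvectors of $D$ whose eigenvalues $\delta_i$ are less than one. Otherwise, the spectral subspace of $D$ for $[0,\delta_*]$ is infinite-dimensional for some $\delta_*\in(0,1)$. In that case take an orthonormal basis of this subspace and $\delta_i=\delta_*$.

Split the indices into consecutive finite blocks $J_k$ with $\sum_{i\in J_k}\log(1/\delta_i)\geq k^2$. By part {\em (i)} of Theorem \ref{th:lower}, there is a filter $\Psi_k$ on the span of $(e_i\colon i\in J_k)$ with
\[
\diag(\delta_i^2\colon i\in J_k)\leq\Psi_k^*\Psi_k\leq I\qquad\text{and}\qquad c(\Psi_k)>k.
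\]
Let $\Psi$ be the direct sum of all $\Psi_k$ and of the identity on the orthogonal complement of the $e_i$. Then $D^2\leq\Psi^*\Psi\leq I$. The diagonal blocks of an inverse of $\Psi$ would be uniformly bounded inverses of the $\Psi_k$, which is impossible. Hence {\em (i)} fails.
\end{proof}

\end{document}
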